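\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}
\newtheorem{example}[teo]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\essliminf}{ess\,lim\,inf}

\title{Nonuniqueness for Parabolic Equations with Measurable Coefficients: the Plane, the Kolmogorov Equation and the General Degenerate Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\small
ABSTRACT. - We show that uniqueness fails, both for viscosity solutions and for the martingale problem, for uniformly parabolic equations with measurable coefficients in two space variables. It also fails for the Kolmogorov equation with a single diffusive variable. For general degenerate equations with nonvanishing noise, the martingale problem has at most one solution for every measurable uniformly positive coefficient if and only if the equation is locally a family of one-dimensional ones. Our coefficients are smooth outside a compact null set of times. The result applies to a pricing equation for Mortgage-Backed Securities.
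\end{quote}

\section{Introduction}

This paper concerns uniqueness for the parabolic, possibly strongly degenerate, equation
\begin{equation}\label{GP}
\partial_t u=\sum_{i,j=1}^d A_{ij}(x,t)X_iX_ju+X_0u,\qquad x\in\R^N,
\end{equation}
and for the associated diffusion. Here $X_0,\dots,X_d$ are regular vector fields in the space variables, which may depend on time. The symmetric matrix $A$ is bounded and uniformly positive, but only measurable.

We prove that uniqueness fails for some $A$ unless (\ref{GP}) reduces, by a local change of variables, to equations in one space variable; see Theorems \ref{CAUCHY} and \ref{DICHOTOMY}. The two simplest equations covered have $N=2$:
\begin{align}
\partial_tu&=a_1(x,t)\,\partial_{x_1}^2u+a_2(x,t)\,\partial_{x_2}^2u,\label{PLANE}\\
\partial_tu&=a(x,t)\,\partial_{x_1}^2u+x_1\partial_{x_2}u.\label{KOLM}
\end{align}
The coefficients that we construct lie between two positive constants, and they are $C^\infty$ for $t$ outside a compact set of measure zero. The failure can be as large as one wishes. Given any constants $\alpha,\beta>0$, a single equation of the form (\ref{PLANE}) or (\ref{KOLM}) has two Feller diffusions, one close to the diffusion with constant coefficient $\alpha$ and the other close to the one with constant coefficient $\beta$ (Example \ref{MODELS}).

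Our motivation is the work of M.~Papi \cite{Papi}, who asked how much regularity the Hamiltonian of a strongly degenerate pricing equation needs for the comparison principle to hold. He relaxed the usual assumptions on the dependence on the unknown, and kept the structure condition of \cite{CIL,GGIS} on the second-order term. For a linear equation that condition is essentially a Lipschitz bound on the volatility. Section \ref{MODEL} explains why merely measurable volatilities arise in such models.

For nondegenerate equations the question is classical. Stroock and Varadhan proved uniqueness when the coefficients are continuous in $x$, uniformly in $t$ \cite[Chapter 7]{SV}. With measurable coefficients uniqueness holds if $N=1$, and if $N=2$ and the coefficients do not depend on time; see Krylov \cite{K69} and \cite[Exercises 7.3.3 and 7.3.4]{SV}. Special kinds of discontinuities are treated in \cite{BP,CEF,K04,S94}. Nadirashvili \cite{N} found a counterexample for $N\ge3$, which was reworked by Safonov \cite{S99} and recently adapted to Bellman equations in \cite{CPP}. To our knowledge the remaining case, $N=2$ with time-dependent coefficients, had stayed open. Equation (\ref{PLANE}) settles it.

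For equations of Kolmogorov type, uniqueness of the diffusion is known for continuous coefficients \cite{Bru,Men,Pri}. For measurable coefficients, Hao and Zhang \cite{HZ} have recently proved the existence of the diffusion, together with Harnack and H\"older estimates; see \cite{LMM,LMM2} for Aleksandrov estimates. With three or more diffusive variables nonuniqueness is inherited from \cite{N}. With a single one, the one-dimensional theory might suggest that uniqueness holds. Equation (\ref{KOLM}) shows that it does not.

The idea of obtaining nonuniqueness from infinitely many successive homogenizations is due to Nadirashvili and Safonov. We also use perturbed test functions \cite{BLP,Ev}, and we organize the construction by laminates, as in convex integration \cite{MS}. Two ingredients are specific to this paper. Lemma \ref{RETURN} returns a pair of coefficients to a reference value while hardly increasing their relative difference. Lemma \ref{GAIN} reduces that difference by a fixed factor. For (\ref{PLANE}) the reduction uses time as a third direction of lamination, and for (\ref{KOLM}) it comes from the commutator of the diffusion with the transport. The statements and proofs are in Section \ref{MAIN}, and Section \ref{APPLICATION} returns to the pricing equation.

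\section{The Pricing Model}\label{MODEL}

Strong degeneracy appears in finance when a contract depends on the past of a factor. For an Asian option one adds to the factor $x_1$ its time integral $x_2$. For a Mortgage-Backed Security (MBS), $x_1$ is an interest rate and $x_2=\int(\bar r-x_1)^+ds$ records the accumulated incentive to prepay \cite{Papi}. In both cases one Brownian motion drives two factors:
\begin{equation}\label{SDE}
dx_1=\sqrt{2a}\;dW,\qquad dx_2=\mu_2(x_1)\,ds .
\end{equation}

Suppose that $a$ is an arbitrary adapted process between two positive constants. The mimicking theorems of Gy\"ongy \cite{Gy} and, in the degenerate case, of Brunick and Shreve \cite{BS} replace $a$ by a function of time and of $(x_1,x_2)$. Some weak solution of the new equation has the same one-time laws as the original factors. This local variance is a conditional expectation, so in general it is only known to be measurable. Whether it determines the prices is the uniqueness problem for (\ref{SDE}), or for equations such as (\ref{KOLM}).

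The MBS equation of \cite{Papi} also contains a nonlinear price of risk. If $t$ is the time to maturity, it reads
\begin{equation}\label{MBS}
\partial_tU-\tfrac12\tr(\sigma\sigma^\top\nabla^2U)-\la\mu,\nabla U\ra
+\rho\,\frac{|\sigma^\top\nabla U|^2}{U+h+\xi}+r(U+h)-\tau h=0 .
\end{equation}
Here $h$ describes the cash flow of the pool, $\xi$ is a bank account, $r$ is the discount rate, and $\rho,\tau>0$ are constants. Papi proves existence and uniqueness when $\sigma$ depends only on $t$. We shall see that uniqueness can be lost when $\sigma$ depends measurably on the factors.

\section{Nonuniqueness and Its Exact Range}\label{MAIN}

We first fix the notation. Write $z=(x,t)\in\R^{N+1}$ and
\[
Y=X_0-\partial_t,\qquad Xf=(X_1f,\dots,X_df),\qquad L_A=\sum_{i,j=1}^dA_{ij}X_iX_j+Y .
\]
Thus (\ref{GP}) is $L_Au=0$. We always assume that the coefficients of $X_0,\dots,X_d$ are globally Lipschitz on $\R^{N+1}$, that those of $X_1,\dots,X_d$ are $C^1$, and that the functions $X_iX_jx_l$, $1\le i,j\le d$, are globally Lipschitz. A Borel field $A$ of symmetric matrices is \emph{admissible} if $K^{-1}I\le A\le KI$ on $\R^{N+1}$ for some $K$.

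Let $Z_s$ be the canonical process on $C([0,\infty);\R^{N+1})$. Let $\K$ be the set of weakly continuous maps $z\mapsto P_z$ from $\R^{N+1}$ to the probability measures on this path space. We fix a complete metric $\dist$ on $\K$ which induces locally uniform convergence in the Prokhorov metric. Then $P^n\to P$ in $\K$ if and only if $P^n_{z_n}\to P_z$ weakly whenever $z_n\to z$.

\begin{Def}
A probability measure \emph{solves the martingale problem} for $A$ from $z$ if $Z_0=z$ almost surely and $f(Z_s)-\int_0^sL_Af(Z_{s'})\,ds'$ is a martingale for every $f\in C_c^\infty(\R^{N+1})$. A \emph{Feller family} for $A$ is a Markov family $P\in\K$ such that each $P_z$ solves the martingale problem for $A$ from $z$.
\end{Def}

Under any solution starting from $(x,t)$, the last coordinate of $Z_s$ is $t-s$. We call $A$ \emph{regular} if it is admissible, smooth, and constant outside a compact set. The It\^o equation of a regular $A$ has Lipschitz coefficients. Hence its martingale problem is well posed, and the solutions form a Feller family $P^A$.

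\begin{Def}\label{VISC}
A continuous function $u$ is a \emph{viscosity subsolution} of $\partial_tu+F(z,u,\nabla u,\nabla^2u)=0$ in an open set if
\[
\essliminf_{z\to z_0}\big[\partial_t\psi+F(z,\psi,\nabla\psi,\nabla^2\psi)\big]\le0
\]
whenever $\psi\in C^2$ touches $u$ locally from above at a point $z_0$ of that set. Supersolutions are defined symmetrically, and a solution is both.
\end{Def}

For continuous $F$ this is the usual notion. For discontinuous $F$ it is at least as restrictive as the definition by semicontinuous envelopes.

\begin{Def}\label{ADAPTED}
A nonempty open set $\Omega\subset\R^{N+1}$ is \emph{adapted} if $X_0,\dots,X_d$ are smooth in $\Omega$ and one of the following holds.
\begin{description}
\item[Type I.] There are $\varphi_1,\varphi_2\in C^\infty(\Omega)$ such that $X\varphi_1$ and $X\varphi_2$ are nonzero and orthogonal at every point. We then set $k=2$, and let $\Pi_i$ be the orthogonal projection of $\R^d$ onto the line spanned by $X\varphi_i$.
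\item[Type II.] There is $y\in C^\infty(\Omega)$ such that $Xy=0$, while $\varphi_1:=Yy$ satisfies $X\varphi_1\ne0$ at every point. We then set $k=1$ and $\Pi_1=I$.
\end{description}
In both cases we put $\varphi_0=t$. A \emph{coefficient} is a smooth map $a:\R^{N+1}\to(0,\infty)^k$ equal to $(1,\dots,1)$ outside a compact subset of $\Omega$. It defines the regular matrix
\begin{equation}\label{FORM}
A[a]=I+\sum_{i=1}^k(a_i-1)\Pi_i ,
\end{equation}
and we write $L_a$, $P^a$ for $L_{A[a]}$, $P^{A[a]}$.
\end{Def}

The main theorem says that any two smooth diffusions of this form can be approximated by two diffusions with one and the same generator.

\begin{teo}\label{THM}
Let $\Omega$ be adapted, let $\alpha,\beta$ be two coefficients, and let $\e>0$. There are an admissible $A$, a compact set $S\subset\Omega$, and two Feller families $P,Q$ for $A$ with the following properties.
\begin{description}
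\item[$(i)$] $A$ is $C^\infty$ outside $S$, has the form (\ref{FORM}) in $\Omega$, and equals $I$ outside a compact subset of $\Omega$. The projection of $S$ on the $t$-axis has Lebesgue measure zero.
\item[$(ii)$] $\dist(P,P^\alpha)<\e$ and $\dist(Q,P^\beta)<\e$.
\item[$(iii)$] There are coefficients $a^n,b^n$, with components in a fixed interval $[K^{-1},K]$, and compact sets $S_n\downarrow S$, such that $A[a^n]=A[b^n]=A$ outside $S_n$ and
\[
\sup|a^n-b^n|\to0,\qquad P^{a^n}\to P,\qquad P^{b^n}\to Q .
\]
\end{description}
\end{teo}

It has the following two consequences. In the first, a function of $x$ is also regarded as a function of $z$.

\begin{teo}\label{CAUCHY}
In the setting of Theorem \ref{THM}, let $u_0\in C(\R^N)$ be bounded. Then
\begin{equation}\label{UV}
u(x,t)=\int u_0(Z_t)\,dP_{(x,t)},\qquad v(x,t)=\int u_0(Z_t)\,dQ_{(x,t)}
\end{equation}
are bounded and continuous for $t\ge0$, equal $u_0$ at $t=0$, and are viscosity solutions of (\ref{GP}) for $t>0$. They are the locally uniform limits of the solutions with coefficients $a^n$ and $b^n$, respectively.

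If $\Omega$ meets $\{t=0\}$ and $T>0$, then $\alpha,\beta,\e$ and $u_0\in C_c^\infty(\R^N)$ can be chosen so that $u\not\equiv v$ in $\R^N\times(0,T)$. In particular, the comparison principle fails.
\end{teo}

\begin{teo}\label{DICHOTOMY}
Suppose that $X_0,\dots,X_d$ are smooth on $\R^{N+1}$ and that $X_1,\dots,X_d$ have no common zero. The following are equivalent.
\begin{description}
\item[$(a)$] For every admissible $A$ and every $z$, the martingale problem for $A$ from $z$ has at most one solution.
\item[$(b)$] At every point, the vectors $X_i$ and $[X_i,Y]$, $1\le i\le d$, span a space of dimension one.
\end{description}
\end{teo}

\begin{oss}
The implication $(b)\Rightarrow(a)$ is the classical one-dimensional theorem in other coordinates; the new part is its converse.

Changing $A$ on a null set of times affects neither the martingale problem nor Definition \ref{VISC}. So we may also take $A(\cdot,t)$ smooth for \emph{every} $t$. The uniformity in $t$ in the theorem of Stroock and Varadhan therefore cannot be dropped.

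The constant $K$ depends on $\alpha$ and $\beta$ but not on $\e$. We do not determine the smallest ellipticity ratio at which uniqueness fails.
\end{oss}

The proof of Theorem \ref{THM} rests on five lemmas. The first two are standard facts of homogenization, which we prove in the form needed here. Fix a compact set $G\subset\Omega$ outside which $\alpha=\beta=(1,\dots,1)$. Until the end of that proof, all coefficients equal $(1,\dots,1)$ outside $G$.

\begin{lem}\label{CONV}
$(i)$ Let $A_n,A$ be regular, with $A_n$ uniformly bounded. Suppose that for every $f\in C_c^\infty$ there are $f_n\in C_c^\infty$ such that $f_n\to f$ and $L_{A_n}f_n\to L_Af$ uniformly. Then $P^{A_n}\to P^A$.

$(ii)$ Let $a^n,a$ be uniformly bounded coefficients. Suppose that for $i=1,\dots,k$ there are smooth functions $g_i^n$, supported in $G$, such that
\begin{equation}\label{CORR}
g_i^n\to0,\qquad Xg_i^n\to0,\qquad L_{a^n}g_i^n+a_i^n-a_i\to0
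\end{equation}
uniformly. Then $P^{a^n}\to P^a$. This holds in particular if $a^n\to a$ uniformly.
\end{lem}

\begin{proof}
$(i)$ Let $z_n\to z$. The coefficients of the It\^o equations have uniform linear growth, so the laws $P^{A_n}_{z_n}$ are tight. On bounded time intervals, the martingale $f_n(Z_s)-\int_0^sL_{A_n}f_n(Z_{s'})ds'$ differs uniformly by $o(1)$ from $f(Z_s)-\int_0^sL_Af(Z_{s'})ds'$. The latter is a bounded continuous functional of the path. Hence every limit law solves the martingale problem for $A$ from $z$, and equals $P^A_z$.

$(ii)$ Put $D_i=\sum_{j,l}(\Pi_i)_{jl}X_jX_l$ in $\Omega$, and $f_n=f+\sum_ig_i^nD_if$. Then
\begin{align*}
L_{a^n}f_n-L_af={}&\sum_i\big(L_{a^n}g_i^n+a_i^n-a_i\big)D_if\\
&+\sum_i\big(g_i^nL_{a^n}D_if+2\la A[a^n]Xg_i^n,XD_if\ra\big),
\end{align*}
which tends to zero uniformly. Now apply $(i)$.
\end{proof}

We call a point $a\in(0,\infty)^k$ a \emph{state}. We set $a_0=1$ and regard $(a_0,\dots,a_k)$ as homogeneous coordinates, defined up to a positive factor. For $j=0,\dots,k$, the \emph{$j$-th chart} is
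\[
\pi_j(a)=(a_0/a_j,\dots,a_k/a_j).
\]
Homogenization in the variable $\varphi_j$ is averaging in this chart.

\begin{lem}\label{HOM}
Let $\hat a(z,s)$ be a smooth state-valued function, $1$-periodic in $s$ and equal to $(1,\dots,1)$ for $z\notin G$. Fix $j\in\{0,\dots,k\}$ and define
\[
a^\e(z)=\hat a\big(z,\varphi_j(z)/\e\big),\qquad \pi_j(a(z))=\int_0^1\pi_j(\hat a(z,s))\,ds .
\]
Then $P^{a^\e}\to P^a$ as $\e\to0$.
\end{lem}

\begin{proof}
We have $\int_0^1\hat a_j^{-1}ds=a_j^{-1}$ and $\int_0^1\hat a_i\hat a_j^{-1}ds=a_ia_j^{-1}$. So $(a_i-\hat a_i)/\hat a_j$ has zero mean in $s$.

If $j=0$, let $W_i$ be the periodic solution with zero mean of $\partial_sW_i=\hat a_i-a_i$, and put $g_i^\e=\e W_i(z,t/\e)$. Since $Xt=0$ and $Yt=-1$, we have $L_{a^\e}g_i^\e=-\partial_sW_i+O(\e)$.

If $j\ge1$, let $W_i$ be the periodic solution with zero mean of
$\hat a_j|X\varphi_j|^2\partial_s^2W_i=a_i-\hat a_i$, and put $g_i^\e=\e^2W_i(z,\varphi_j/\e)$. By Definition \ref{ADAPTED}, $A[a^\e]X\varphi_j=a_j^\e X\varphi_j$. Hence $L_{a^\e}g_i^\e=\hat a_j|X\varphi_j|^2\partial_s^2W_i+O(\e)$.

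In both cases $g_i^\e$ and $Xg_i^\e$ are $O(\e)$, so (\ref{CORR}) holds.
\end{proof}

From now on we work with pairs. A state is \emph{$K$-bounded} if $a_i\le Ka_l$ for all $0\le i,l\le k$. The $K$-bounded states form a convex set in every chart. For two states we put
\[
\Delta_{il}(a,b)=\Big|\log\frac{b_i}{a_i}-\log\frac{b_l}{a_l}\Big|,\qquad \Delta(a,b)=\max_{0\le i,l\le k}\Delta_{il}(a,b).
\]
These numbers can be computed in any chart ($\Delta$ is Hilbert's projective distance). For a pair of coefficients $(a,b)$ we use the following terms.
\begin{itemize}
\item Its \emph{active set} is the open set $O=\{a\ne b\}$.
\item Its \emph{size} is $\sup_z\Delta(a(z),b(z))$.
\item Its \emph{duration} is the measure of the projection of $\overline O$ on the $t$-axis.
\item A \emph{$K$-refinement} of $(a,b)$ is a pair of coefficients $(a',b')$ such that $a'=b'=a$ outside $O$, and $a',b'$ are $K$-bounded on $O$.
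\end{itemize}
The active set $O'$ of a refinement is contained in $O$, so refining does not increase the duration. A $K$-refinement of a $K$-refinement is a $K$-refinement. Limits of pairs always refer to the convergence of $(P^{a},P^{b})$ in the metric space $\K\times\K$. Successive approximations can therefore be composed.

\begin{lem}\label{SPLIT}
Let $(a,b)$ be a pair with active set $O$, and let $j\in\{0,\dots,k\}$. Let $m:O\to(0,1)$ be smooth. Let $a^\pm,b^\pm$ be smooth maps from $O$ to the $K$-bounded states such that, in the $j$-th chart,
\begin{equation}\label{MIX}
a=ma^++(1-m)a^-,\qquad b=mb^++(1-m)b^- .
\end{equation}
Then $(a,b)$ is a limit of $K$-refinements $(a',b')$ such that at each point of $O'$, for one of the two signs,
\begin{equation}\label{OUT}
a'=a^\pm\quad\text{and}\quad\Delta_{il}(a',b')\le\Delta_{il}(a^\pm,b^\pm)\ \text{ for all }i,l .
\end{equation}
If moreover $j=0$, $m\le\frac12$ and $a^-=b^-$, the duration of $(a',b')$ can be taken to be at most $\frac23$ of that of $(a,b)$.
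\end{lem}

\begin{proof}
All linear combinations are taken in the $j$-th chart. Let $0<\eta<1$. Choose $\zeta_1,\zeta_2\in C_c^\infty(O;[0,1])$ with $\zeta_1=1$ on the compact set $\{|a-b|\ge\eta\}$ and $\zeta_2=1$ on the support of $\zeta_1$. Choose $H_1,H_2\in C_c^\infty((0,1);[0,1])$, extended by zero, with $\int H_1\ge1-\eta$ and $H_2=1$ on the support of $H_1$. For $z\in O$ and $0\le s\le1$ put
\[
H=H_2\Big(\frac sm\Big),\qquad H^+=H_1\Big(\frac sm\Big),\qquad H^-=H_1\Big(\frac{s-m}{1-m}\Big),
\]
and extend these functions periodically in $s$. Define the smooth profiles
\begin{align*}
\hat a&=(1-\zeta_2)a+\zeta_2\big(Ha^++(1-H)a^-\big),\\
\hat b&=\hat a+\zeta_1\big(H^+(b^+-a^+)+H^-(b^--a^-)\big).
\end{align*}
Both equal $a$ outside $O$.

Where $\hat a\ne\hat b$, we have $\zeta_2=1$ and exactly one of $H^\pm$ is nonzero. For that sign, $\hat a=a^\pm$ and $\hat b=(1-c)a^\pm+cb^\pm$ with $0<c\le1$. If $\lambda_i=b_i^\pm/a_i^\pm$, the quotient $(1-c+c\lambda_i)/(1-c+c\lambda_l)$ lies between $1$ and $\lambda_i/\lambda_l$. This gives (\ref{OUT}) for the profiles. By convexity, they are $K$-bounded on $O$. Hence, setting $s=\varphi_j/\e$, we obtain $K$-refinements which satisfy (\ref{OUT}).

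By (\ref{MIX}), the means of $\hat a$ and $\hat b$ in $s$ are $a+O(\eta)$ and $a+\zeta_1(b-a)+O(\eta)=b+O(\eta)$, uniformly in $z$. Let $\e\to0$, using Lemma \ref{HOM}, and then $\eta\to0$, using Lemma \ref{CONV}$(ii)$. This proves the first assertion.

Under the additional assumptions, let $C$ be the projection of $\overline O$ on the $t$-axis. It has positive measure unless $O$ is empty. The projection of $\overline{O'}$ lies in $C\cap\e([0,\frac12]+\Z)$, and the measure of this set tends to $|C|/2$ as $\e\to0$.
\end{proof}

Define the \emph{reference state} on $\Omega$ by $a^*=(1,1)$ for Type I, and by $a^*=|X\varphi_1|^{-2}$ for Type II. The next lemma will keep the ellipticity bounded through infinitely many steps.

\begin{lem}\label{RETURN}
For all $R\ge1$, $\ell_0>0$ and $0<\eta\le1$ there is $K\ge R$ with the following property. Let $(a,b)$ have size at most $\ell\le\ell_0$, and let $a$ be $R$-bounded on the active set. Then $(a,b)$ is a limit of $K$-refinements $(a',b')$ with $a'=a^*$ on $O'$, with size at most $(1+\eta)\ell$, and with duration at most $\frac23$ of that of $(a,b)$.
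\end{lem}

\begin{proof}
Increase $R$ so that $a^*$ is $R$-bounded on $G$. With $a_0=a_0^*=1$, define on $O$, once and for all,
\[
c_j=2R^2a_j/a_j^*\in[2,2R^4],\qquad j=0,\dots,k .
\]
Let $\nu>0$ be small. We apply Lemma \ref{SPLIT} for $j=0,\dots,k$ in turn. At step $j$, write $(a,b)$ for the current pair in the $j$-th chart. For $i\ne j$ put
\[
m=\frac{1-\nu}{c_j-\nu},\qquad a_i^-=b_i^-=\nu a_i,\qquad a_i^+=c_ja_i,\qquad b_i^+=a_i^++\frac{b_i-a_i}m .
\]
Then $0<m\le\frac12$ and $mc_j+(1-m)\nu=1$, so (\ref{MIX}) holds. Moreover
\[
\frac{b_i^+}{a_i^+}-1=\frac1{mc_j}\Big(\frac{b_i}{a_i}-1\Big),\qquad 1-\nu\le mc_j\le1 .
\]
As long as $\Delta(a,b)\le2\ell_0$, it follows for small $\nu$ that $b^+$ is positive and
\[
\Delta(a^+,b^+)\le(1+C\nu)\Delta(a,b),
\]
with $C$ depending only on $\ell_0$. We fix $\nu$ so that also $(1+C\nu)^3\le1+\eta$. Then the size stays at most $(1+\eta)\ell\le2\ell_0$ during the $k+1\le3$ steps.

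Since $a^-=b^-$, only the sign $+$ can occur in (\ref{OUT}). On the new active set, step $j$ therefore divides the $j$-th homogeneous coordinate of $a$ by $c_j$ and leaves the others unchanged. After the last step these coordinates are $a_j^*/(2R^2)$, $j=0,\dots,k$, and they represent $a^*$. All the states used are $K$-bounded, with $K$ depending only on $R,\ell_0,\nu$. The step $j=0$ gives the bound on the duration.
\end{proof}

Everything so far would also work for the heat equation in one space variable. The full strength of Definition \ref{ADAPTED} enters in the last lemma.

\begin{lem}\label{GAIN}
For every $\ell_0>0$ there are $0<q<1$ and $R\ge1$ with the following property. Let $(a,b)$ have size at most $\ell\le\ell_0$, and let $a=a^*$ on the active set. Then $(a,b)$ is a limit of $R$-refinements of size at most $q\ell$.
\end{lem}

\begin{proof}[Proof for Type I]
We apply Lemma \ref{SPLIT} with $m=\frac12$ for $j=0,1,2$ in turn. At step $j$, let $i,l$ be the other two indices. Write the current pair in the $j$-th chart, with $\lambda_i=b_i/a_i$ and $\lambda_l=b_l/a_l$. Thus $\Delta_{ij}=|\log\lambda_i|$ and $\Delta_{lj}=|\log\lambda_l|$. For a small $\nu>0$ put
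\begin{align*}
a_l^+&=2\nu a_l, & b_l^+&=\sqrt{\lambda_i}\,a_l^+, & a_l^-&=2a_l-a_l^+, & b_l^-&=2b_l-b_l^+,\\
a_i^-&=2\nu a_i, & b_i^-&=\sqrt{\lambda_l}\,a_i^-, & a_i^+&=2a_i-a_i^-, & b_i^+&=2b_i-b_i^- .
\end{align*}
Then (\ref{MIX}) holds, and
\[
\Big(\frac{b_i^+}{a_i^+},\frac{b_l^+}{a_l^+}\Big)=\Big(\frac{\lambda_i-\nu\sqrt{\lambda_l}}{1-\nu},\sqrt{\lambda_i}\Big),\quad
\Big(\frac{b_i^-}{a_i^-},\frac{b_l^-}{a_l^-}\Big)=\Big(\sqrt{\lambda_l},\frac{\lambda_l-\nu\sqrt{\lambda_i}}{1-\nu}\Big).
\]
Suppose that the current size is at most $2\ell$. For small $\nu$ these four numbers are positive. Their logarithms differ from those of $(\lambda_i,\sqrt{\lambda_i})$ and $(\sqrt{\lambda_l},\lambda_l)$ by at most $C\nu\ell$, where $C$ depends only on $\ell_0$. Fix $\nu$ with $C\nu\le\frac1{12}$. By (\ref{OUT}), the new pair satisfies
\begin{gather*}
\Delta'_{ij}\le\max\big(\Delta_{ij},\tfrac12\Delta_{lj}\big)+\tfrac\ell{12},\qquad
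\Delta'_{lj}\le\max\big(\Delta_{lj},\tfrac12\Delta_{ij}\big)+\tfrac\ell{12},\\
\Delta'_{il}\le\tfrac12\max\big(\Delta_{ij},\Delta_{lj}\big)+\tfrac\ell{12}.
\end{gather*}
Initially $(\Delta_{01},\Delta_{02},\Delta_{12})$ is bounded by $(\ell,\ell,\ell)$. After the steps $j=0,1,2$ it is bounded, respectively, by
\[
\tfrac\ell{12}(13,13,7),\qquad\tfrac\ell{12}(14,8,8),\qquad\tfrac\ell{12}(9,9,9).
\]
So the size never exceeds $2\ell$, and we can take $q=\frac34$. All the states used are $R$-bounded, with $R$ depending only on $\nu$ and $\ell_0$.
\end{proof}

\begin{proof}[Proof for Type II]
Now $a$ and $b$ are scalar. Put $\Lambda=e^{\ell_0}$.

\emph{Step 1: the fast variables.} By a \emph{cell function} we mean a smooth function $F(\theta,w)$ which is $2\pi$-periodic in $\theta$, $1$-periodic in $w$, and independent of $\theta$ for $w$ near the integers. A prime denotes $\partial_w$. For a constant $\kappa\ge1$, to be chosen below, put
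\[
Y_*F=\kappa\,(w-\lfloor w\rfloor)\,\partial_\theta F .
\]
This is again a cell function. For $\e>0$ define on $\Omega$
\[
F^\e=F\Big(\frac{\kappa\,(y+n\e t)}{\e^3},\frac{\varphi_1}\e\Big)\qquad\text{where }n\e\le\varphi_1<(n+1)\e,\quad n\in\Z .
\]
The function $F^\e$ is smooth, because $F$ does not depend on $\theta$ near the interfaces between the strips. In the $n$-th strip, $X(y+n\e t)=0$ and $Y(y+n\e t)=\varphi_1-n\e$. Hence, for uniformly bounded coefficients $c$, we have uniformly on $G$
\begin{equation}\label{FAST}
X(\e^2F^\e)=O(\e),\qquad L_c(\e^2F^\e)=(Y_*F)^\e+\frac c{a^*}(F'')^\e+O(\e).
\end{equation}
By the product rule, (\ref{FAST}) remains true when $F$ is a finite sum of cell functions multiplied by smooth functions of $z$. The operators $Y_*$ and $\partial_w$ then act only on the fast variables.

\emph{Step 2: the cell functions.} Choose $\gamma\in C_c^\infty((0,1))$ with $\int\gamma^2=2$. For $0<w<1$ put
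\[
\psi_1=\gamma(w)\sin(\theta+w),\qquad f=\psi_1'',\qquad\omega_1=-\frac{\partial_\theta f}{\kappa w},
\]
and extend periodically in $w$. Since $\partial_\theta^2f=-f$, we have $Y_*\omega_1=f$.

Let $J=f\,Y_*\psi_1$, and let $\la\cdot\ra$ denote the mean over a period in $(\theta,w)$. An integration by parts in $w$ gives
\begin{equation}\label{COMM}
\la J\ra=\kappa\la w\,\psi_1''\,\partial_\theta\psi_1\ra
=-\kappa\la\psi_1'\,\partial_\theta\psi_1\ra-\frac\kappa2\big\la w\,\partial_\theta(\psi_1')^2\big\ra
=-\frac\kappa2\int_0^1\gamma^2=-\kappa .
\end{equation}
This is the contribution of the commutator of $\partial_w$ and $Y_*$.

Let $J_0(w)$ be the mean of $J$ in $\theta$. By (\ref{COMM}) there is a periodic function $\psi_2(w)$ with $\psi_2''=J_0+\kappa$. The function $J_0-J$ has zero mean in $\theta$ and vanishes for $w$ near the integers, so there is a cell function $\omega_2$ with $Y_*\omega_2=J_0-J$. Thus
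\begin{equation}\label{FLAT}
\psi_2''-Y_*\omega_2-f\,Y_*\psi_1=\kappa .
\end{equation}
For a small $\delta>0$ and for $\lambda\in[\Lambda^{-1},\Lambda]$ set
\[
\psi=\delta\psi_1+\delta^2\psi_2,\qquad\omega=\delta\omega_1+\delta^2\omega_2,\qquad\chi=\lambda\omega+\psi,\qquad\tilde\chi=\lambda(\omega+\psi),
\]
\[
E_1=\frac{Y_*\omega}{1-Y_*\chi},\qquad E_2=\frac{\psi''}{1+\chi''}.
\]
In $E_2-E_1$ the terms of order $\delta$ cancel. By (\ref{FLAT}),
\begin{align*}
E_2-E_1&=\delta^2\Big[\psi_2''-Y_*\omega_2-f\,(Y_*+\partial_w^2)(\lambda\omega_1+\psi_1)\Big]+O(\delta^3)\\
&=\delta^2\Big[\kappa-(\lambda+1)f^2-\lambda f\omega_1''\Big]+O(\delta^3),
\end{align*}
where the remainder is uniform in $\theta,w,\lambda$ for fixed $\kappa$. We have $|(\lambda+1)f^2+\lambda f\omega_1''|\le C_0$, with $C_0$ depending on $\gamma$ and $\Lambda$ but not on $\kappa\ge1$. Fix $\kappa=C_0+2$.

We can then fix $\delta$, and a constant $c_0\in(0,1)$, such that for all $\theta,w,\lambda$
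\begin{equation}\label{EE}
c_0\le E:=\frac{\lambda(E_2-E_1)}{1+(\lambda-1)E_2}\le1 .
\end{equation}
We also require that $|Y_*\chi|$, $|\chi''|$, $\Lambda|Y_*\tilde\chi|$ and $|\tilde\chi''|$ are at most $\frac13$. These choices depend only on $\ell_0$.

\emph{Step 3: the refinement.} Let $\eta>0$, and choose $\zeta_1,\zeta_2$ as in the proof of Lemma \ref{SPLIT}. Put
\[
\lambda(z)=1+\zeta_1(b/a-1).
\]
Then $|\log\lambda|\le\ell$ and $|\lambda a-b|\le\eta$. Insert this $\lambda(z)$ in $\chi$ and $\tilde\chi$, and define
\[
M=\frac{1-\zeta_2Y_*\chi}{1+\zeta_2\chi''},\qquad\tilde M=\frac{\lambda-\zeta_2Y_*\tilde\chi}{1+\zeta_2\tilde\chi''},\qquad a^\e=aM^\e,\qquad b^\e=a\tilde M^\e .
\]
Outside $O$ we have $M=\tilde M=1$. On $O$ we have $a=a^*$, and both $M$ and $\tilde M/\lambda$ lie in $[\frac12,2]$. So $(a^\e,b^\e)$ is an $R$-refinement of $(a,b)$, with $R$ depending only on $\Lambda$ and on the bounds of $a^*$ on $G$.

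Let $g^\e=\e^2a\zeta_2\chi^\e$ and $\tilde g^\e=\e^2a\zeta_2\tilde\chi^\e$. By (\ref{FAST}) and the definitions of $M$ and $\tilde M$,
\begin{align*}
L_{a^\e}g^\e+a^\e-a&=a\big(\zeta_2Y_*\chi+M\zeta_2\chi''+M-1\big)^\e+O(\e)=O(\e),\\
L_{b^\e}\tilde g^\e+b^\e-\lambda a&=a\big(\zeta_2Y_*\tilde\chi+\tilde M\zeta_2\tilde\chi''+\tilde M-\lambda\big)^\e+O(\e)=O(\e).
\end{align*}
By Lemma \ref{CONV}$(ii)$, the pair $(a^\e,b^\e)$ tends to $(a,\lambda a)$ as $\e\to0$, and $(a,\lambda a)$ tends to $(a,b)$ as $\eta\to0$.

It remains to estimate the size. Where $\lambda=1$ we have $\chi=\tilde\chi$, and so $M=\tilde M$. Where $\lambda\ne1$ we have $\zeta_2=1$. There we use the identities
\[
\lambda-Y_*\tilde\chi=\lambda\big(1-Y_*\chi+(\lambda-1)Y_*\omega\big),\qquad\tilde\chi=\chi+(\lambda-1)\psi
\]
to obtain
\[
\frac{\tilde M}M=\lambda\,\frac{1+(\lambda-1)E_1}{1+(\lambda-1)E_2}=1+(1-E)(\lambda-1).
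\]
By (\ref{EE}), $|\log(\tilde M/M)|\le q|\log\lambda|\le q\ell$, where
\[
q=\max_{\Lambda^{-1}\le\lambda\le\Lambda}\frac{\log\big(1+(1-c_0)(\lambda-1)\big)}{\log\lambda}<1 .
\]
Here the quotient is extended continuously by the value $1-c_0$ at $\lambda=1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{THM}]
We may assume $\alpha\not\equiv\beta$. Let $\ell_0$ be twice the size of $(\alpha,\beta)$. Take $q,R$ from Lemma \ref{GAIN}, and increase $R$ so that $\alpha,\beta$ are $R$-bounded. Choose $\eta\in(0,1]$ with $q':=(1+\eta)q<1$, and take $K$ from Lemma \ref{RETURN}.

Start from $(a^0,b^0)=(\alpha,\beta)$, and obtain $(a^1,b^1)$ by Lemma \ref{RETURN}. For $n\ge1$, obtain $(a^{n+1},b^{n+1})$ from $(a^n,b^n)$ by Lemma \ref{GAIN} followed by Lemma \ref{RETURN}. The conclusion of each lemma supplies the hypotheses of the other, with the same constants at every stage. We choose the approximations so close that
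\begin{equation}\label{CAUCHYSEQ}
\dist(P^{a^n},P^{a^{n+1}})+\dist(P^{b^n},P^{b^{n+1}})<2^{-n-1}\e,\qquad n\ge0 .
\end{equation}
Each pair is a $K$-refinement of the preceding one. For $n\ge1$ the size of $(a^n,b^n)$ is at most $(q')^{n-1}\ell_0$, so $\sup|a^n-b^n|\to0$. Its duration $T_n$ is at most $(\frac23)^nT_0$.

Let $S_n$ be the closure of the active set of $(a^n,b^n)$, and let $S=\bigcap_nS_n$. Outside $S_n$ we have $a^p=b^p=a^n$ for all $p\ge n$. We can therefore define $A=A[a^n]$ outside $S_n$, for every $n$, and $A=I$ on $S$. This gives $(i)$. By (\ref{CAUCHYSEQ}) and completeness, $P^{a^n}$ and $P^{b^n}$ converge to some $P,Q\in\K$. This gives $(ii)$ and $(iii)$.

We now check that $P$ is a Feller family for $A$; the argument for $Q$ is the same. Let $f\in C_c^\infty$ and $0\le s_1<s_2$. Let $\Psi$ be a continuous functional of the path up to time $s_1$, with $|\Psi|\le1$. For a matrix field $B$ write
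\[
I_B=\Psi\cdot\Big(f(Z_{s_2})-f(Z_{s_1})-\int_{s_1}^{s_2}L_Bf(Z_s)\,ds\Big).
\]
Under each $P_z^{a^p}$, and hence under $P_z$, the last coordinate of the path decreases at unit speed. So the path spends time at most $T_n$ in $S_n$. For $p\ge n$ it follows that, almost surely under all these laws,
\[
|I_{A[a^p]}-I_{A[a^n]}|+|I_A-I_{A[a^n]}|\le CT_n ,
\]
with $C$ independent of $n$ and $p$. In particular $|\int I_{A[a^n]}\,dP_z^{a^p}|\le CT_n$. Since $I_{A[a^n]}$ is bounded and continuous, we may let $p\to\infty$, and we obtain $|\int I_A\,dP_z|\le2CT_n$. Letting $n\to\infty$ shows that $P_z$ solves the martingale problem for $A$ from $z$.

Finally, let $f$ be bounded and continuous, and put $f_n(z)=\int f(Z_{s_2-s_1})\,dP_z^{a^n}$. These functions are uniformly bounded, and they converge locally uniformly to the continuous function $f_\infty(z)=\int f(Z_{s_2-s_1})\,dP_z$. By tightness, the identity
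\[
\int\Psi f(Z_{s_2})\,dP_z^{a^n}=\int\Psi f_n(Z_{s_1})\,dP_z^{a^n}
\]
passes to the limit. This is the Markov property of $P$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{CAUCHY}]
The functional $u_0(Z_t)$ is bounded, and jointly continuous in $t$ and the path. The continuity of $u,v$ and the approximation property therefore follow from $P,Q\in\K$ and Theorem \ref{THM}$(iii)$.

Let $\psi\in C^2$ touch $u$ from above at $z_0=(x_0,t_0)$, $t_0>0$. Suppose that the subsolution inequality fails. Then there are $\eta>0$ and a ball $B\Subset\{t>0\}$ centred at $z_0$ such that $u\le\psi$ on $\overline B$ and $L_A\psi\le-\eta$ almost everywhere in $B$. By continuity, the last inequality holds everywhere in $B\setminus S$. The path spends no time in $S$.

Let $s_*>0$ be the exit time from $B$. By the Markov property, $u(Z_s)$, $0\le s\le t_0$, is a martingale under $P_{z_0}$. The martingale problem extends to $C_c^2$ functions by approximation. Optional stopping then gives
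\[
u(z_0)=\int u(Z_{s_*})\,dP_{z_0}\le\int\psi(Z_{s_*})\,dP_{z_0}\le\psi(z_0)-\eta\int s_*\,dP_{z_0}<u(z_0),
\]
a contradiction. The supersolution inequality, and both inequalities for $v$, are proved in the same way.

Now let $z_0=(x_0,0)\in\Omega$. Take $\alpha\equiv(1,\dots,1)$, and $\beta=(2,\dots,2)$ near $z_0$. Take $u_0\in C_c^\infty$ equal to $(\varphi_1(x,0)-\varphi_1(z_0))^2$ near $x_0$. For every coefficient $a$, It\^o's formula gives, as $t\downarrow0$,
\[
\int u_0(Z_t)\,dP^a_{(x_0,t)}=t\,L_au_0(z_0)+o(t)=2t\,a_1(z_0)|X\varphi_1(z_0)|^2+o(t).
\]
So these integrals differ for $a=\alpha$ and $a=\beta$ at some $t\in(0,T)$. If $\e$ is small enough, Theorem \ref{THM}$(ii)$ gives $u(x_0,t)\ne v(x_0,t)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{DICHOTOMY}]
Suppose that $(b)$ fails at $z_0$. By Theorem \ref{CAUCHY} and a translation in time, it is enough to find an adapted set. We use the following consequence of the flow-box theorem. Near a point where a smooth field $V$ is nonzero, it has a first integral whose differential at that point is any prescribed covector annihilating $V$.

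Assume first that $X_1,\dots,X_d$ span a space of dimension at least two at some point. Near that point choose $\varphi_1$ with $X\varphi_1\ne0$, and put $V=\sum_i(X_i\varphi_1)X_i$. This field is nonzero, since $V\varphi_1=|X\varphi_1|^2$. Choose a first integral $\varphi_2$ of $V$ with $X\varphi_2\ne0$. Then $\la X\varphi_1,X\varphi_2\ra=V\varphi_2=0$, and we have a set of Type I.

Otherwise, near $z_0$ we can write $X_i=c_iV$, with smooth $c_i$ and a smooth nonzero field $V$. Since $[X_i,Y]=c_i[V,Y]-(Yc_i)V$, the vectors $V$ and $[V,Y]$ are independent at $z_0$. Choose a first integral $y$ of $V$ with $[V,Y]y\ne0$ near $z_0$. Then $Xy=0$ and $V(Yy)=[V,Y]y\ne0$, and we have a set of Type II.

Conversely, assume $(b)$. Locally $X_i=c_iV$, and the plane field spanned by $V$ and $Y$ is involutive. By the Frobenius theorem it has $N-1$ independent first integrals $y_2,\dots,y_N$. Together with $t$ and a function $y_1$ such that $Vy_1\ne0$, they form local coordinates. In these coordinates
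\[
L_A=\tilde a\,\partial_{y_1}^2+\tilde b\,\partial_{y_1}-\partial_t ,
\]
where $\tilde a,\tilde b$ are bounded Borel functions and $\tilde a$ is bounded away from zero. The variables $y_2,\dots,y_N$ are constant along the paths, and the one-dimensional problem for $y_1$ is well posed \cite[Exercise 7.3.3]{SV}. Uniqueness for martingale problems is a local property \cite[Sections 6.6 and 10.1]{SV}, so $(a)$ follows.
\end{proof}

We close the section with the examples announced in the introduction.

\begin{example}\label{MODELS}
For (\ref{PLANE}), the whole of $\R^3$ is of Type I, with $\varphi_i=x_i$, and the matrices (\ref{FORM}) are diagonal. For (\ref{KOLM}), it is of Type II, with $y=x_2$ and $\varphi_1=x_1$.

Let $\alpha,\beta>0$ be constants. Let $\zeta\in C_c^\infty(\R^3;[0,1])$ equal $1$ near the origin. By Lemma \ref{CONV}$(i)$ with $f_n=f$, the diffusions with matrices $(1+(\alpha-1)\zeta(z/n))I$ converge to $P^{\alpha I}$, and likewise for $\beta$. Theorem \ref{THM} therefore gives a single equation (\ref{PLANE}), or (\ref{KOLM}), with two Feller families arbitrarily close to $P^{\alpha I}$ and $P^{\beta I}$.

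In particular, fix a bounded continuous datum $u_0$ and a compact subset of $\{t\ge0\}$. On that set, the two solutions (\ref{UV}) can be made as close as we wish to the solutions with constant coefficients $\alpha$ and $\beta$.
\end{example}

\begin{example}
Let $N\ge2$. Suppose that on some open set the fields are smooth and $X_1,\dots,X_d,Y$ satisfy H\"ormander's condition, that is, their Lie algebra spans $\R^{N+1}$. On a smaller open set, $X_1,\dots,X_d$ have no common zero. Condition $(b)$ cannot hold throughout that set, since the Lie algebra would then have rank two. The first part of the last proof is local, so it produces an adapted set. Thus uniqueness fails, for some admissible $A$, for every parabolic H\"ormander system in two or more space variables.
\end{example}

\section{Application to the Pricing Equation}\label{APPLICATION}

We consider (\ref{MBS}) with two factors and one source of noise, under the following assumptions.
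\begin{description}
\item[$({\bf H_1})$] $\sigma=(\sqrt{2a(x,t)},0)^\top$ and $\mu=(0,\min\{(\bar r-x_1)^+,1\})$, where $\bar r\in\R$.
\item[$({\bf H_2})$] $\rho,\tau>0$ and $r,h_0\ge0$ are constants, $\xi(t)=e^{-rt}$ and $h(t)=h_0e^{-\tau t}$.
\end{description}
The second factor is the prepayment index of Section \ref{MODEL}, with its rate capped so that $\mu$ is bounded. For constant $a$, these data satisfy the hypotheses of the uniqueness theorem in \cite{Papi}.

\begin{teo}
Assume $({\bf H_1})$ and $({\bf H_2})$, and let $T>0$. There are a Borel function $a$, lying between two positive constants and smooth outside a compact null set of times, and a smooth, bounded, Lipschitz datum $U_0\ge0$, for which (\ref{MBS}) has two different bounded continuous viscosity solutions in $\R^2\times[0,T)$. For both of them, $U+h+\xi$ is bounded away from zero.

The two solutions are locally uniform limits of solutions with the same datum and with smooth coefficients $a^n$ and $b^n$. These coefficients lie between two fixed positive constants, and $\sup|a^n-b^n|\to0$.
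\end{teo}

\begin{proof}
Take $X_1=\partial_{x_1}$ and $X_0=\la\mu,\nabla\ra$. The set $\Omega=\{\bar r-1<x_1<\bar r\}$ is of Type II, with $y=x_2$, and it meets $\{t=0\}$. Theorem \ref{CAUCHY} gives $a$, a datum $u_0$, and two different solutions $u,v$ of
\begin{equation}\label{LIN}
\partial_tu=a\,\partial_{x_1}^2u+\la\mu,\nabla u\ra .
\end{equation}
Let $\Phi$ be a primitive of $s^{-2\rho}$ on $(0,\infty)$. After applying one increasing affine map to $u_0,u,v$, we may assume that $u_0$ takes values in a compact subinterval of $\Phi((1+h_0,\infty))$. By (\ref{UV}), the same is true of $u$, $v$ and their approximations.

Consider the increasing change of unknown
\begin{equation}\label{CHANGE}
u=\Phi(W),\qquad W=e^{rt}(U+h+\xi).
\end{equation}
Since $h'=-\tau h$ and $\xi'=-r\xi$, for $U\in C^2$ with $W>0$ the left-hand side of (\ref{MBS}) equals
\begin{multline*}
e^{-rt}\Big[\partial_tW-a\,\partial_{x_1}^2W-\la\mu,\nabla W\ra+2\rho a\frac{(\partial_{x_1}W)^2}W\Big]\\
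=\frac{e^{-rt}}{\Phi'(W)}\Big[\partial_tu-a\,\partial_{x_1}^2u-\la\mu,\nabla u\ra\Big].
\end{multline*}
Applied to test functions, this identity shows that (\ref{CHANGE}) turns viscosity solutions of (\ref{LIN}) into viscosity solutions of (\ref{MBS}). The common datum is $U_0=\Phi^{-1}(u_0)-h_0-1\ge0$. The remaining assertions follow from Theorem \ref{THM}$(iii)$ and Theorem \ref{CAUCHY}.
\end{proof}

\begin{oss}
The last assertion concerns smooth models only. It shows that the price has no modulus of continuity with respect to the local variance, in the uniform norm, that depends only on the upper and lower bounds of the variance and on the other data. Any such stability estimate must use more information about the volatility than its bounds.
\end{oss}

\end{document}
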